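\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Db}{\mathbb D}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Wc}{\mathcal W}
\newcommand{\nn}{\mathbf n}
\newcommand{\mf}{\mathfrak}
\newcommand{\SLt}{\widetilde{\mathrm{SL}}_2(\Rb)}

\begin{document}

\title[Automorphisms of domains with $C^1$ boundary]{The automorphism group and limit set of a bounded domain with $C^1$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

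\begin{abstract}
Let $\Omega$ be a bounded domain with $C^1$ boundary whose limit set contains no analytic disc. We assume neither convexity, pseudoconvexity, nor finite type. We prove that if the automorphism group is non-elementary, or merely contains one axial element, then it is a compact extension of the automorphism group of a ball. Moreover, the limit set is an odd dimensional sphere, $\Omega$ is biholomorphic to a quasi-balanced domain, and every limit point has finite type. The proof also shows that $\mathrm{SU}(k,1)$ is the only rank one group that occurs in Zimmer's theorem on convex domains.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\Cb^d$ be a bounded domain. By work of H. Cartan, its group $\Aut(\Omega)$ of biholomorphisms is a Lie group acting properly on $\Omega$. The \emph{limit set} $\Lc(\Omega)$ consists of the boundary points at which some orbit accumulates.

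The basic examples are the domains
\[
\big\{|z_1|^2+\dots+|z_k|^2+|z_{k+1}|^{p_{k+1}}+\dots+|z_d|^{p_d}<1\big\},\qquad p_l>2 .
\]
Their automorphism groups are compact extensions of $\Aut(\Bb_k)$, where $\Bb_k\subset\Cb^k$ is the unit ball, and their limit set is $\partial\Bb_k\times\{0\}$. Zimmer found similar structure in two classes: pseudoconvex domains of finite type \cite{Z1} and convex domains with $C^{1,\epsilon}$ boundary \cite{Z2}. We show that it is present for $C^1$ domains with no convexity of any kind. The statement uses four definitions.

We call $\Aut(\Omega)$ \emph{non-elementary} if it is non-compact and every amenable closed normal subgroup is compact.

Let $\nn(p)$ be the inner unit normal at $p\in\partial\Omega$. An automorphism $g$ is \emph{axial} if there are points $p^\pm\in\partial\Omega$, a number $s_0>0$ and a compact set $L\subset\Omega$ with
\[
p^\pm+(0,s_0]\,\nn(p^\pm)\subset\bigcup_{m\ge0}g^{\pm m}(L).
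\]
For example, the hyperbolic automorphisms of \cite{Z2} are axial \cite[Theorem 3.5]{Z2}.

A domain is \emph{quasi-balanced with weights} $\alpha_1,\dots,\alpha_d>0$ if it contains $0$ and is mapped into itself by $z\mapsto(e^{i\alpha_1\zeta}z_1,\dots,e^{i\alpha_d\zeta}z_d)$ whenever $\Imag\zeta\ge0$.

The \emph{type} of $p\in\partial\Omega$ is the supremum of the numbers $\tau$ for which some non-constant holomorphic germ $f:(\Cb,0)\to(\Cb^d,p)$ satisfies $\dist(f,\partial\Omega)=O(|f-p|^\tau)$. For a smooth boundary this is the D'Angelo type.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\Cb^d$ be a bounded domain with $C^1$ boundary such that $\Lc(\Omega)$ contains no non-constant analytic disc. The following are equivalent:
\begin{enumerate}
\item[(a)] $\Aut(\Omega)$ is non-elementary.
\item[(b)] $\Aut(\Omega)$ contains an axial element.
\item[(c)] $\Aut(\Omega)/N\cong\Aut(\Bb_k)$ for a compact normal subgroup $N$ and some $k\ge1$.
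\end{enumerate}
When these conditions hold:
\begin{enumerate}
\item The number of components of $\Aut(\Omega)$ is finite.
\item There is an equivariant proper holomorphic embedding $\Bb_k\to\Omega$. It extends to a topological embedding of $\overline{\Bb_k}$ which maps $\partial\Bb_k$ onto $\Lc(\Omega)$. So $\Lc(\Omega)$ has codimension at least two in $\partial\Omega$, unless $\Omega$ is biholomorphic to $\Bb_d$.
\item $\Omega$ is biholomorphic to a bounded quasi-balanced domain, with weights $\alpha_1,\dots,\alpha_d$.
\item Every point of $\Lc(\Omega)$ has finite type, at most $1/\min_l\alpha_l$.
\end{enumerate}
\end{theorem}

\begin{remark}
The following examples are not used in the proofs.
\begin{enumerate}
\item In (a), ``non-elementary'' cannot be replaced by ``non-compact''. Consider $\{\Imag w>|z|^2+\chi(z)\}$, where $\chi\ge0$ is a small smooth bump which makes the boundary non-spherical somewhere. The Cayley transform of this domain is bounded and has a non-compact automorphism group. Its boundary is $C^{1,1}$, because $|w|^2\chi(z/w)$ is homogeneous of degree two. By the Wong--Rosay theorem its limit set is a single point.
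\item The boundary cannot be taken merely Lipschitz. A thin Kobayashi neighborhood of $\Bb_d\cap\Rb^d$ in $\Bb_d$ is convex. It is a Grauert tube, and its automorphism group is locally isomorphic to $\mathrm{SO}(d,1)$ \cite{Kan}.
\end{enumerate}
\end{remark}

In \cite{Z2} it is left open whether groups other than $\mathrm{SU}(k,1)$, namely $\mathrm{SO}(k,1)$, $\mathrm{Sp}(k,1)$ or $F_4^{-20}$, can arise from a convex domain with $C^{1,\epsilon}$ boundary. They cannot.

\begin{theorem}\label{thm:convex}
Let $\Omega$ be a bounded convex domain with $C^{1,\epsilon}$ boundary which has two limit points with different complex affine tangent hyperplanes. Then (a)--(c) and (1)--(4) of Theorem~\ref{thm:main} hold.
\end{theorem}

\begin{remark}
We state (c) in terms of a quotient for a reason. For $\{|z|^2+|w|^p<1\}$ with $p>2$ irrational, the Levi subgroup contains the maps $(e^{it}z,e^{it/p}w)$. So it is not closed and has infinite center, and part (2) of \cite[Theorem 1.1]{Z2} should also be read modulo a compact normal subgroup. The results we quote from \cite{Z2} are not affected by this point.
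\end{remark}

\subsection{Prior work and motivation}

Wong \cite{W} and Rosay \cite{R} proved that a bounded domain with a strongly pseudoconvex limit point is biholomorphic to the ball. Two problems have guided the subject since then: to classify the domains with non-compact automorphism group, and to prove the conjecture of Greene and Krantz that limit points of smoothly bounded domains have finite type. See the survey \cite{IK2}.

The closest results to ours are Zimmer's. For pseudoconvex domains of finite type with two limit points, \cite{Z1} gives (c), (1), a smooth limit sphere and a polynomial model. For the domains of Theorem~\ref{thm:convex}, \cite{Z2} gives (1), real rank one, a limit sphere and the gap in codimension. Finite type is proved in \cite{Z3} for such domains when the boundary is $C^\infty$. Other related work treats convex domains of finite type \cite{BP}, hyperbolic accumulation points of smooth domains \cite{Kim}, finitely smooth Reinhardt domains \cite{IK1}, and domains with a compact or finite volume quotient \cite{F,Z4,KLW}.

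The arguments of \cite{Z1,Z2,Z3} depend on sharp lower bounds for the Kobayashi metric, on convergence of rescaled domains, or on boundary extension of automorphisms. None of these tools is available for a general $C^1$ domain. Our main point is that one can rescale \emph{vector fields} instead of domains, and that these converge with no convexity assumption.

We do not prove the Greene--Krantz conjecture in general. Theorem~\ref{thm:main} says nothing about elementary groups or about limit sets that contain discs.

Several ideas come from elsewhere. Producing automorphisms by rescaling is due to Frankel \cite{F}; see \cite{Lee} for another variant. Qin \cite{Q} uses limits of inward translations to build semigroups on the ball. The cone of semicomplete vector fields is studied in \cite{A}, and Lemma~\ref{lem:lie} is in the spirit of the theory of invariant cones \cite{Neeb}. Proposition~\ref{prop:pliss} uses the selection argument known in dynamics as the Pliss lemma. Section~\ref{sec:orbit} adapts the classical study of the orbit of the origin in a circular domain \cite{BKU}. The comparison of orbits with inner normals comes from \cite{Z2,Z3}.

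\subsection{Structure of the paper}

Sections~\ref{sec:cone} and~\ref{sec:rescale} develop the rescaling method. Sections~\ref{sec:rot} and~\ref{sec:orbit} determine the group, and Section~\ref{sec:limit} determines the limit set. Both theorems are deduced in Section~\ref{sec:proofs}.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

First we pull back constant vector fields by a divergent sequence of automorphisms. A whole half-space of directions points into $\Omega$. This forces the normalized limit to be a complete field $X$ such that $iX$ is semicomplete.

Such fields form an invariant convex cone. Either of (a) and (b) gives a nilpotent element of the cone that does not commute with the rest of it, and hence a copy of $\mf{sl}_2(\Rb)$. The imaginary flow of its rotation contracts $\Omega$ to a point, whose orbit is a ball.

Finally we return to the boundary. Along a geodesic ray in this ball, inward translations look like a fixed contraction. Composing them shows that the ray converges and follows an inner normal. This identifies the limit set and bounds the type.

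\subsection{Some notation}

From now on $\Omega$ is a bounded domain with $C^1$ boundary, $\delta(z)=\dist(z,\partial\Omega)$, and $K_\Omega$ is the Kobayashi distance. We write $\Db$ for the unit disc and $\Hb$ for the upper half-plane.

Let $G=\Aut(\Omega)$, let $G^0$ be its identity component, and let $\mf g$ be the Lie algebra of complete holomorphic vector fields. We view vector fields as maps $\Omega\to\Cb^d$, and put
\[
g^*X=(dg)^{-1}(X\circ g),\qquad [X,Y]=dY(X)-dX(Y).
\]
Thus $\exp(tX)^*=e^{t\ad X}$ on $\mf g$. Fix a closed ball $B\subset\Omega$ with center $o$, and put
\[
\|X\|=\max_B|X|,\qquad\Lambda(g)=\max_{z\in B}\|(dg_z)^{-1}\|.
\]

If $g_j\to\infty$ in $G$, a subsequence converges to a holomorphic map $\Omega\to\Lc(\Omega)$, called a \emph{limit map}. See \cite{Nar} for Cartan's theorems. Most of the proof uses only the following two conditions.
\begin{enumerate}
\item[(A)] The normal $\nn$ is constant on the image of each limit map.
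\item[(B)] For each non-trivial homomorphism $\SLt\to G$ there is at most one equivariant holomorphic map $\Db\to\Omega$.
\end{enumerate}

\section{A cone of holomorphic vector fields}\label{sec:cone}

A holomorphic vector field on $\Omega$ is \emph{semicomplete} if its flow is defined for all $t\ge0$. Since $\Omega$ need not be taut, we prove the facts we need.

\subsection{Limits of flows}

\begin{lemma}\label{lem:semi}
Let $X$ be a holomorphic vector field on $\Omega$ whose flow is defined on $B'\times[0,t_0]$, for an open ball $B'$ and some $t_0>0$. Let $\Omega_j$ be an increasing sequence of domains exhausting $\Omega$. Suppose that for each $t\in[0,t_0]$ there are injective holomorphic maps $\phi^j_t:\Omega_j\to\Omega$ converging on $B'$ to the time $t$ flow of $X$. Then $X$ is semicomplete.
\end{lemma}

\begin{proof}
By Vitali's theorem $\phi^j_t$ converges on $\Omega$ to a holomorphic map $\phi_t$, which depends continuously on $t$. By Hurwitz's theorem its Jacobian has no zeros. So every value of $\phi_t$ is a value of $\phi_t^j$ for large $j$, and $\phi_t(\Omega)\subset\Omega$. The identity $\phi_t(z)=z+\int_0^tX(\phi_s(z))\,ds$ holds on $B'$, hence on $\Omega$. Thus the flow exists on $\Omega\times[0,t_0]$, and so for all $t\ge0$.
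\end{proof}

\begin{lemma}\label{lem:bounded}
Let $X_j$ be holomorphic vector fields on $\Omega$ with $\sup_j\|X_j\|<\infty$. Suppose that for each compact $L\subset\Omega$ the flow of $X_j$ is defined on $L\times[0,1]$ when $j$ is large. Then a subsequence converges locally uniformly on $\Omega$ to a semicomplete field.
\end{lemma}

\begin{proof}
Let $\phi^j_t$ be the flows. If $j\to\infty$ and $t\to0$, then $\phi^j_t\to\mathrm{id}$ near $o$, and hence locally uniformly on $\Omega$ by Vitali's theorem. So, given $L$, there are $t_1>0$ and $j_1$ with $\|d\phi^j_t-I\|\le1/2$ on $L$ for $t\le t_1$ and $j\ge j_1$. Since $\partial_t\phi^j_t=d\phi^j_t(X_j)$,
\[
\phi^j_{t_1}(z)-z=\Big(\int_0^{t_1}(d\phi^j_t)_z\,dt\Big)X_j(z).
\]
Therefore $|X_j|\le2\operatorname{diam}(\Omega)/t_1$ on $L$. Now apply Montel's theorem and Lemma~\ref{lem:semi}.
\end{proof}

Define
\[
\Wc=\{X\in\mf g:\ iX\text{ is semicomplete}\}.
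\]
For $X\in\Wc$ the maps $\exp(\zeta X)$, $\Imag\zeta\ge0$, form a semigroup of injective holomorphic self-maps of $\Omega$, holomorphic in $\zeta\in\Hb$.

\begin{lemma}\label{lem:cone}
$\Wc$ is a $G$-invariant closed convex cone which contains no affine line.
\end{lemma}

\begin{proof}
Invariance is clear, and Lemma~\ref{lem:semi} shows that $\Wc$ is closed. Applying the same lemma to the maps $(\exp(itX/j)\exp(itY/j))^j$ shows that $\Wc$ is closed under sums. If $\Wc$ contains a line with direction $Z$, then $\pm Z\in\Wc$. The complex orbits of $Z$ are then bounded entire curves, so $Z=0$.
\end{proof}

\subsection{Fixed points}

\begin{lemma}\label{lem:fixed}
Suppose that $X\in\Wc$ and that $T=\overline{\exp(\Rb X)}$ is compact. Then $X$ has a zero in $\Omega$. Near each zero there are holomorphic coordinates in which $X=i\sum\alpha_lz_l\partial_l$ with all $\alpha_l\ge0$.
\end{lemma}

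\begin{proof}
Let $R(z)=\int_T\tau(z)\,d\tau$, with normalized Haar measure. The bounded map $\zeta\mapsto\exp(\zeta X)z$ is the Poisson integral of its boundary values. Testing on characters shows that the Poisson measures, pushed forward to $T$, tend to Haar measure as $\Imag\zeta\to\infty$. Hence
\[
\exp(\zeta X)z\to R(z)\quad\text{as }\Imag\zeta\to\infty,\text{ uniformly in }\Real\zeta .
\]
So any value of $R$ that lies in $\Omega$ is a zero of $X$. We may therefore assume that $x=R(o)\in\partial\Omega$.

Put $\nn=\nn(x)$ and $\gamma(\zeta)=\exp(\zeta X)o$. If $b$ is large and $\epsilon_0$ is small, then for $0<\epsilon\le\epsilon_0$ the set $\gamma(\{\Imag\zeta\ge b\})+\epsilon\nn$ is relatively compact in $\Omega$. The image of the line $\Imag\zeta=b$ lies in the compact set $L=T\gamma(ib)+[0,\epsilon_0]\nn\subset\Omega$. By the Phragm\'en--Lindel\"of principle,
\[
|F(x+\epsilon\nn)|\le\max_L|F|\qquad\text{for every holomorphic }F:\Omega\to\Cb .
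\]
Apply this to all derivatives of $F$. By the Cauchy estimates on $L$, the Taylor series of $F$ at $x+\epsilon\nn$ converges on a polydisc whose size is independent of $F$ and $\epsilon$. So there is a neighborhood $V$ of $x$, with $V\cap\Omega$ connected, to which every $F$ extends, and the extension depends continuously on $F$.

In particular each $\tau\in T$ extends to $V$. It fixes $x$, because $\tau\gamma(is)\to x$ as $s\to\infty$. Since $\tau$ preserves $\Omega$, we have $\Real\langle d\tau_x\nn,\nn\rangle\ge0$, and the value is $1$ at the identity. Averaging gives $R(x)=x$ and $\Real\langle dR_x\nn,\nn\rangle>0$. Thus $R(x+\epsilon\nn)\in\Omega$ for small $\epsilon>0$, and $X$ has a zero.

At any zero $y$, the map
\begin{equation}\label{eq:lin}
\Phi(z)=\int_T(d\tau_y)^{-1}(\tau(z)-y)\,d\tau
\end{equation}
linearizes $T$ near $y$, and we may then diagonalize. The derivatives of $\exp(isX)$ at $y$ are bounded for $s\ge0$, so $\alpha_l\ge0$.
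\end{proof}

\subsection{Contracted fields}

We say that $X\in\Wc\setminus\{0\}$ is \emph{contracted} if $h_m^*X\to0$ for some sequence $h_m\in G$.

\begin{lemma}\label{lem:contracted}
If $X$ is contracted, then $\ad X$ is nilpotent and $\overline{\exp(\Rb X)}$ is non-compact. In particular, $X$ has no zeros.
\end{lemma}

\begin{proof}
The operators $\ad(h_m^*X)$ are conjugate to $\ad X$ and tend to $0$, so $\ad X$ is nilpotent.

Suppose $\overline{\exp(\Rb X)}$ is compact. Then $\ad X$ is also semisimple, so it is zero. Hence $X$ and all the $h_m^*X$ lie in the Lie algebra $\mf t$ of the maximal torus $T$ of the center of $G^0$.

Consider those $\chi\in\mf t^*$ for which some holomorphic function $F\not\equiv0$ satisfies $dF(Z)=i\chi(Z)F$ for all $Z\in\mf t$. They span $\mf t^*$: the torus acts faithfully, and we can expand the coordinate functions in Fourier series over $T$. For such $\chi$ and $F$, the function $F\circ h_m^{-1}$ is an eigenfunction of $X$ with eigenvalue $i\chi(h_m^*X)$. Expanding it at a zero of $X$, in the coordinates of Lemma~\ref{lem:fixed}, gives
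\[
\chi(h_m^*X)\in\textstyle\sum_l\mathbb Z_{\ge0}\,\alpha_l .
\]
Zero is isolated in this set. So $h_m^*X=0$ for large $m$, a contradiction. The last assertion holds because stabilizers are compact.
\end{proof}

\section{Rescaling without convexity}\label{sec:rescale}

In this section we assume (A). We identify a vector $v\in\Cb^d$ with a constant vector field.

Let $g\in G$, and suppose that the closed ball $\overline B(z,r)$ lies in $\Omega$. The segment from $g(z)$ to a nearest boundary point pulls back to a path that leaves this ball. Hence
\begin{equation}\label{eq:lift}
\delta(g(z))\cdot\max_{\overline B(z,r)}\|(dg)^{-1}\|\ge r .
\end{equation}
In particular $\Lambda(g)\to\infty$ as $g\to\infty$.

\begin{proposition}\label{prop:rescale}
Suppose $g_j\in G$ converges to a limit map $\varphi$. Let $\nn$ be the normal along $\varphi(\Omega)$ and let $\nu=-i\nn$. After passing to a subsequence, there is $X\in\Wc$ with $\|X\|=1$ such that
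\[
\Lambda(g_j)^{-1}g_j^*v\longrightarrow\langle v,\nu\rangle X
\]
locally uniformly on $\Omega$, for every $v\in\Cb^d$.
\end{proposition}

We call $X$ a \emph{limit field} of the sequence.

\begin{proof}
Suppose first that $\Imag\langle v,\nu\rangle=\Real\langle v,\nn\rangle>0$. Given a compact $L\subset\Omega$, a defining function of $\Omega$ decreases in the direction $v$ near $\varphi(L)$. So the flow
\[
(z,t)\mapsto g_j^{-1}\big(g_j(z)+tv/\Lambda(g_j)\big)
\]
of $\Lambda(g_j)^{-1}g_j^*v$ is defined on $L\times[0,1]$ for large $j$.

Apply Lemma~\ref{lem:bounded} to a basis consisting of such vectors. Along a subsequence, $\Lambda(g_j)^{-1}(dg_j)^{-1}$ converges to a holomorphic matrix function $M$ with $\max_B\|M\|=1$. The field $Mv$ is semicomplete when $\Imag\langle v,\nu\rangle>0$, and so, by Lemma~\ref{lem:semi}, when $\Imag\langle v,\nu\rangle\ge0$. In particular $X=M\nu\in\Wc$. If $\langle v,\nu\rangle=0$, then $\pm Mv\in\Wc$, so $Mv=0$.
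\end{proof}

Proposition~\ref{prop:rescale} and \eqref{eq:lift} imply that for every compact $L\subset\Omega$ there is $C_L$ with
\begin{equation}\label{eq:harnack}
\|(dg_z)^{-1}\|\le C_L\Lambda(g)\quad\text{and}\quad\delta(g(z))\,\Lambda(g)\ge C_L^{-1}\qquad(g\in G,\ z\in L).
\end{equation}

A limit field might generate a compact group. The next result shows that exponential growth lets us avoid this.

\begin{proposition}\label{prop:pliss}
Let $Q\subset G$ be compact and $c>0$. Suppose that for infinitely many $m$ there is $g\in Q^m$ with $\Lambda(g)\ge e^{2cm}$. Then some divergent sequence of products of elements of $Q$ has a limit field $X$ such that
\[
\|(q_1^{-1}\cdots q_m^{-1})^*X\|\le e^{-cm}\qquad(m\ge1)
\]
for suitable $q_1,q_2,\ldots\in Q$. In particular, $X$ is contracted.
\end{proposition}

\begin{proof}
Take such words, of lengths tending to infinity. Among the initial segments of the $j$th word, choose $h_j$ to maximize $e^{-c\ell}\Lambda(h_j)$, where $\ell$ is the length of the segment. Then $\Lambda(h_j)\to\infty$. So $h_j\to\infty$, and the length of $h_j$ tends to infinity.

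Let $q_{j,1},q_{j,2},\dots$ be the letters of $h_j$, read from the right. By maximality, for every unit vector $\nu$,
\[
\|(q_{j,1}^{-1}\cdots q_{j,m}^{-1})^*h_j^*\nu\|\le\Lambda(h_jq_{j,1}^{-1}\cdots q_{j,m}^{-1})\le e^{-cm}\Lambda(h_j).
\]
Pass to a subsequence along which $q_{j,m}\to q_m$ for each $m$, and apply Proposition~\ref{prop:rescale}.
\end{proof}

\section{Constructing a rotation}\label{sec:rot}

A \emph{rotation} is an element $E\in\Wc$ such that $\overline{\exp(\Rb E)}$ is compact and $E$ lies in a subalgebra $\mf s\cong\mf{sl}_2(\Rb)$ of $\mf g$ on which $\ad E$ has eigenvalues $0,\pm i$. In this section we show that (a) and (b) each produce a rotation.

\subsection{Nilpotent elements of the cone}

Let $\mf p=\Wc-\Wc$. This is a $G$-invariant ideal of $\mf g$.

\begin{lemma}\label{lem:lie}
Suppose that $X\in\Wc$ is not central in $\mf p$ and that $\ad X$ is nilpotent. Then a Levi factor of $\mf p$ contains an $\mf{sl}_2$-triple $(\mathsf e,\mathsf h,\mathsf f)$ with $\mathsf e\in\Wc$. Moreover $E=(\mathsf e-\mathsf f)/2$ lies in $\Wc$, and $\exp(4\pi E)$ is central in $G^0$.
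\end{lemma}

\begin{proof}
Let $\mf h$ be any subalgebra spanned by $\Wc\cap\mf h$. Every abelian ideal of $\mf h$ is central. Indeed, if $Z$ lies in the ideal and $Y\in\Wc\cap\mf h$, then $e^{t\ad Z}Y=Y+t[Z,Y]$ lies in $\Wc$ for all real $t$. So $[Z,Y]=0$ by Lemma~\ref{lem:cone}.

Let $\mf r$ and $\mf n$ be the radical and nilradical of $\mf p$. The span $\mf a$ of $\Wc\cap\mf n$ is a nilpotent ideal. A non-abelian nilpotent algebra has a non-central abelian ideal, obtained by adjoining to its center one element of the second center. So $\mf a$ is abelian, and hence central in $\mf p$.

Recall that $\mf n$ is the set of ad-nilpotent elements of $\mf r$, and that $[\mf p,\mf r]\subset\mf n$. Thus $X\notin\mf r$. Write $X=\mathsf e+Y$, with $Y\in\mf r$ and with $\mathsf e$ a non-zero nilpotent element of a Levi factor. Complete $\mathsf e$ to a triple in that factor by the Jacobson--Morozov theorem.

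Decompose $X$ into eigenvectors of $\ad\mathsf h$, and let $\lambda\ge2$ be the largest eigenvalue that occurs. The corresponding component is $\lim_{t\to\infty}e^{-\lambda t}e^{t\ad\mathsf h}X$, which lies in $\Wc$. If $\lambda>2$, it lies in $\Wc\cap\mf n$ and so commutes with $\mathsf h$, which is impossible. Hence $\mathsf e+Y'\in\Wc$ for some $Y'\in\mf n$ of weight $2$.

Suppose $Y'$ lies in the $j$th term $\mf n^j$ of the lower central series. By $\mf{sl}_2$-theory, $Y'=[\mathsf e,Z]$ for some $Z\in\mf n^j$ of weight $0$. Then $e^{\ad Z}(\mathsf e+Y')=\mathsf e+Y''$ with $Y''\in\mf n^{j+1}$ of weight $2$. By induction, $\mathsf e\in\Wc$.

Since $-\mathsf f$ is conjugate to $\mathsf e$, we get $E\in\Wc$. Finally, the representation of this $\mf{sl}_2(\Rb)$ on $\mf g$ integrates to $\mathrm{SL}_2(\Rb)$, so $\exp(4\pi E)$ acts trivially on $\mf g$.
\end{proof}

\subsection{Non-elementary groups}

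\begin{proposition}\label{prop:nonelem}
If (A) holds and $G$ is non-elementary, then there is a rotation.
\end{proposition}

\begin{proof}
The group $G$ is not amenable. So there is a compact $Q\subset G$ with $\limsup\mu(Q^m)^{1/m}>1$, where $\mu$ is left Haar measure \cite[Chapter 6]{P}.

Choose a maximal set $\Sigma_m\subset Q^m$ such that the sets $g(B)$, $g\in\Sigma_m$, are disjoint. Then $Q^m\subset\Sigma_mQ_0$, where $Q_0=\{g:g(B)\cap B\neq\emptyset\}$ is compact. So $\#\Sigma_m\ge\mu(Q^m)/\mu(Q_0)$. On the other hand,
\[
\operatorname{vol}(B)\sum_{g\in\Sigma_m}\Lambda(g)^{-2d}\le\sum_{g\in\Sigma_m}\operatorname{vol}(g(B))\le\operatorname{vol}(\Omega).
\]
Thus Proposition~\ref{prop:pliss} applies and gives a contracted field $X$.

The center of $\mf p$ generates an abelian normal subgroup of $G$, which has compact closure by hypothesis. So $X$ is not central in $\mf p$, by Lemma~\ref{lem:contracted}. Let $E$ be given by Lemma~\ref{lem:lie}. The center of $G^0$ is also compact by hypothesis, and it contains $\exp(4\pi E)$. So $E$ is a rotation.
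\end{proof}

\subsection{Axial elements}

\begin{proposition}\label{prop:axial}
If every limit map is constant and $G$ contains an axial element $g$, then there is a rotation.
\end{proposition}

\begin{proof}
The group $\langle g\rangle$ is not relatively compact, so $g^m\to\infty$ as $|m|\to\infty$. Put $p=p^+$ and $\nn=\nn(p)$. Shrink $s_0$ so that $\delta(p+s\nn)\ge s/2$ for $0<s\le s_0$, and choose $m(s)\ge0$ with $p+s\nn\in g^{m(s)}(L)$. Then $m(s)\to\infty$ as $s\to0$.

By the Cauchy estimates there is $\eta>0$ such that $g^{-m(s)}$ maps the ball of radius $\eta s$ about $p+s\nn$ into a fixed compact subset of $\Omega$. So by properness there is $A$ with
\begin{equation}\label{eq:jump}
|m(s)-m(s')|\le A\qquad(s\le s'\le2s).
\end{equation}
Thus $m(s)=O(\log(1/s))$, while $\Lambda(g^{m(s)})\ge1/(C_Ls)$ by \eqref{eq:harnack}. Proposition~\ref{prop:pliss}, with $Q=\{g\}$, gives integers $m_j\to\infty$ and a contracted limit field $X$ of the sequence $g^{m_j}$. The same argument for $g^{-1}$ gives a non-zero $Y\in\Wc\cap\mf u$, where
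\[
\mf u=\{Z\in\mf g:(g^m)^*Z\to0\text{ as }m\to+\infty\}.
\]

\medskip
\noindent\textbf{Claim 1:} After scaling $X$, there is an integral curve $\gamma:(0,\infty)\to\Omega$ of $iX$ with $\gamma(t)\in g^{l(t)}(L)$, where $|l(t)|\to\infty$ as $t\to0$ and $l(t)\to-\infty$ as $t\to\infty$.

\smallskip
Choose $s_j\to0$ such that $m(s_j)\ge m_j$, and $m(s)<m_j$ for $s\ge2s_j$. Then $m(s)\le m_j+A$ for $s\ge s_j$. Put
\[
\gamma_j(t)=g^{-m_j}(p+ts_j\nn).
\]
By \eqref{eq:jump}, on each compact interval in $(0,\infty)$ these curves stay in a fixed compact subset of $\Omega$. In particular the limit map of $g^{m_j}$ is the constant $p$.

The curve $\gamma_j$ is an integral curve of $s_j(g^{m_j})^*\nn$, and $\Lambda(g^{m_j})^{-1}(g^{m_j})^*\nn\to iX$. The numbers $s_j\Lambda(g^{m_j})$ are bounded below by \eqref{eq:harnack}. They are bounded above because $X$ has no zeros and $\gamma_j'(1)$ is bounded by the Cauchy estimates. So a subsequence of $\gamma_j$ converges to an integral curve $\gamma$ of a positive multiple of $iX$. We have $\gamma(t)\in g^{l(t)}(L)$ for some integers $l(t)$, with $l(t)\le A$ when $t\ge1$.

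Since $\delta(g^{m_j}\gamma_j(t))\le ts_j$, estimate \eqref{eq:harnack} shows that $\gamma(t)$ leaves every compact set as $t\to0$. The map
\[
\Gamma(x+it)=\exp(xX)\gamma(t)
\]
is bounded and holomorphic on $\Hb$, so $|X(\gamma(t))|=O(1/t)$. As $X$ has no zeros, $\gamma(t)$ also leaves every compact set as $t\to\infty$. This proves the claim.

\medskip
\noindent\textbf{Claim 2:} $[X,Y]\neq0$.

\smallskip
Suppose $[X,Y]=0$. For $t\ge1$, the self-map $g^{-l(t)}\exp(i(t-1)X)$ of $\Omega$ takes $\gamma(1)$ to a point $y_t\in L$. Its derivative takes $Y(\gamma(1))$ to $((g^{l(t)})^*Y)(y_t)$. These vectors are bounded, by the Cauchy estimates. But $g^*$ has spectral radius less than one on $\mf u$, so $\|(g^{l(t)})^*Y\|\to\infty$ as $t\to\infty$. Normalizing and taking a limit gives a non-zero element of $\Wc\cap\mf u$ with a zero in $L$. This contradicts Lemma~\ref{lem:contracted} and proves the claim.

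\medskip
Lemma~\ref{lem:lie} now gives $E\in\Wc$ in a Levi factor $\mf l$ of $\mf p$, with $b=\exp(4\pi E)$ central in $G^0$. The Levi factors of $\mf p$ are conjugate under $G^0$, and $\mf l$ has finite outer automorphism group. So for some $r\ge1$ an element of $G^0g^r$ centralizes $\mf l$. Hence $g^r$ commutes with $b$, and the elements $b_l=g^{-l}bg^l$ form a finite set.

Write $\gamma(t)=g^l(y_t)$ with $l=l(t)$ and $y_t\in L$. Then
\[
b(\Gamma(x+it))-\Gamma(x+it)=\exp(xX)g^l(b_ly_t)-\exp(xX)g^l(y_t).
\]
For each real $x$ this tends to $0$ as $t\to0$, because limit maps are constant. So the bounded holomorphic map $b\circ\Gamma-\Gamma$ vanishes identically. Thus $b$ has a fixed point and lies in a compact subgroup, and $E$ is a rotation.
\end{proof}

\section{The orbit of the fixed point}\label{sec:orbit}

In this section we assume (B) and fix a rotation $E\in\mf s$. We regard elements of $\mf g\otimes\Cb$ as holomorphic vector fields.

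Let $x$ be a zero of $E$, and let $\alpha=\operatorname{diag}(\alpha_l)$ be as in Lemma~\ref{lem:fixed}. Then $[E,Z](x)=-i\alpha Z(x)$. So
\begin{equation}\label{eq:weight}
[E,Z]=i\beta Z\quad\Longrightarrow\quad(\alpha+\beta)Z(x)=0 .
\end{equation}

\begin{proposition}\label{prop:balanced}
The field $E$ has exactly one zero, and there all $\alpha_l>0$. Moreover, $\Omega$ is biholomorphic to a bounded quasi-balanced domain with weights $\alpha_l$.
\end{proposition}

\begin{proof}
A zero $x$ exists by Lemma~\ref{lem:fixed}. Each $Z\in[E,\mf s]$ is a sum $Z_++Z_-$ with $[E,Z_\pm]=\pm iZ_\pm$. By \eqref{eq:weight} we have $Z_+(x)=0$, so $[E,Z](x)=-iZ(x)$.

Give $\SLt/\exp(\Rb E)\cong\Db$ the invariant complex structure defined by $-\ad E$. We have just shown that the orbit map of $x$ is an equivariant holomorphic map $\Db\to\Omega$. The complex structure does not depend on $x$. So (B) shows that the zero is unique, and therefore no $\alpha_l$ vanishes.

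It follows that $\exp(isE)\to x$ as $s\to\infty$, first near $x$ and then on all of $\Omega$ by Vitali's theorem. The bounded map $\Phi$ of \eqref{eq:lin} satisfies $\Phi\circ\exp(\zeta E)=e^{i\zeta\alpha}\Phi$ for real $\zeta$, hence for $\Imag\zeta\ge0$. Since $\Phi$ is injective near $x$ and $\exp(isE)$ is injective, $\Phi$ is injective on $\Omega$. Its image is the required domain.
\end{proof}

The base point $o$ was arbitrary, and from now on we take it to be the zero of $E$. Let $M=G\cdot o$. Let $K$ be the stabilizer of $o$, and let $N\subset K$ be the kernel of the action on $M$. Both groups are compact.

\begin{proposition}\label{prop:ball}
$M$ is a closed complex submanifold of $\Omega$, biholomorphic to $\Bb_k$ for some $k\ge1$. Moreover, $G/N=\Aut(M)$ and $G$ has finitely many components.
\end{proposition}

\begin{proof}
We first show that $\mf b(o)=\{Z(o):Z\in\mf b\}$ is a complex subspace for every ideal $\mf b\subset\mf g$. Write $Z\in\mf b$ as $\sum Z_\beta$, with $[E,Z_\beta]=i\beta Z_\beta$. By \eqref{eq:weight}, $Z_\beta(o)=0$ for $\beta\ge0$. The components $Z_\beta$ and $Z_{-\beta}$ are conjugate in $\mf b\otimes\Cb$. So
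\[
Z'=\sum_{\beta<0}(iZ_\beta-iZ_{-\beta})
\]
lies in $\mf b$, and $Z'(o)=iZ(o)$.

Taking $\mf b=\mf g$ shows that the closed submanifold $M$ is complex. So $iE$ is tangent to $M$, and its flow moves each compact subset of $M$ into a small coordinate ball about $o$. Thus $M$ is connected and contractible. In particular $G=G^0K$ has finitely many components.

Let $\overline G$ be the identity component of $G/N$. It acts transitively and effectively on $M$, so a normal subgroup that fixes $o$ is trivial. We apply this three times.
\begin{itemize}
\item If an ideal $\mf b$ restricts to an abelian algebra on $M$, then $x+iy\mapsto\exp(xZ+yZ')o$ is a bounded entire curve, hence constant. So $\overline G$ is semisimple.
\item The orbit of $o$ under a compact connected normal subgroup is a compact complex submanifold, hence a point. So $\overline G$ has no compact factors.
\item The center of $\overline G$ preserves the unique zero of $E$, so it is trivial.
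\end{itemize}
Since $M$ is contractible, the stabilizer of $o$ is a maximal compact subgroup of $\overline G$. So $M$, with the restriction of the Bergman metric, is a Hermitian symmetric space of non-compact type. It is not a point, because $G$ is non-compact.

Suppose its rank is at least two. The polydisc theorem \cite{Wolf} gives a holomorphic embedding $\Db^2\to M$, equivariant for a homomorphism $\SLt^2\to\overline G$. This homomorphism lifts to $G$ by Levi's theorem. The discs $\Db\times\{w\}$ are then all equivariant for the first factor, contrary to (B).

Hence $M\cong\Bb_k$. Since $\Aut(\Bb_k)$ is connected, $G/N=\overline G=\Aut(M)$.
\end{proof}

\section{The limit set}\label{sec:limit}

In this section we assume (A), (B) and the existence of a rotation. We keep the notation $M$, $K$, $N$.

The group $G^0$ acts on the identity component of $N$ by inner automorphisms. So $\mf g$ is the direct sum of $\operatorname{Lie}(N)$ and an ideal $\mf l\cong\mf{su}(k,1)$.

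Fix a complex geodesic $\Gamma:\Hb\to M$ with $\Gamma(i)=o$. In the copy of $\mf{sl}_2(\Rb)$ in $\mf l$ that preserves it, let $X$, $H$, $E$ be the elements which induce on $\Hb$ the fields
\[
\partial_w,\qquad-w\partial_w,\qquad\tfrac12(1+w^2)\partial_w .
\]
Put $a_t=\exp(tH)$. Then $G=K\{a_t:t\ge0\}K$. The operator $a_t^*$ is diagonalizable on $\mf g$, and acts by $e^{jt/2}$ on subspaces $\mf g_j$, $|j|\le2$. Here $\mf g_2=\Rb X$, and the bracket $\mf g_1\times\mf g_1\to\mf g_2$ is non-degenerate.

A rotation lies in $\mf l$, so its conjugates span $\mf l$. Hence some element of $\Wc$ has a non-zero $\mf g_2$-component. Applying $e^{-t}a_t^*$ and letting $t\to\infty$ shows that $X$ or $-X$ lies in $\Wc$. The curve $\Gamma(i-it)$ leaves $\Omega$ in finite time, so $X\in\Wc$. Since $w^2\partial_w$ is conjugate to $\partial_w$, also $E\in\Wc$. Thus $E$ is a rotation with zero $o$. We let $\alpha_l$ denote its weights, and fix $0<\beta<\min_l\alpha_l$.

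\subsection{A contraction}

We have $a_t\exp(\zeta X)=\exp(e^{-t}\zeta X)a_t$. So the maps $\exp(i(1-e^{-t})X)a_t$, $t\ge0$, form a semigroup which fixes $o$ and has generator $H+iX$. Its time one map is
\[
\Theta=a_1\exp(i(e-1)X).
\]
The field $Z=H+iX-iE$ induces $-\frac i2(w-i)^2\partial_w$ on $\Hb$, so $[E,Z]=iZ$. Therefore $dZ_o$ lowers the weights by one, and the eigenvalues of $d\Theta_o$ are $e^{-\alpha_l}$.

Choose a norm on $\Cb^d$, and a ball $U\Subset\Omega$ for this norm centered at $o$, such that
\[
\|d\Theta\|<e^{-\beta}\text{ on }\overline U\qquad\text{and}\qquad\Gamma(2i)\notin\overline U .
\]
Let $U'$ be the concentric closed ball of half the radius.

\begin{lemma}\label{lem:growth}
There are $c,c'>0$ with $\Lambda(\kappa a_m)\ge c'e^{2cm}$ for all $\kappa\in K$ and $m\ge0$.
\end{lemma}

\begin{proof}
Let $P=\exp(iX)$, so that $\Theta P=Pa_1$. Let $U_l=\Theta^l(U)$, so that $U_{l+1}\Subset U_l$. We have $P(o)\notin\overline U$ and $Pa_m(o)=\Gamma(i+ie^{-m})\to o$. So there is $m_0$ with $Pa_m(o)\in U_{m-m_0}$ for all $m\ge m_0$.

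A path from $o$ to $a_m(o)$ therefore passes, in order, through points $z_0,\dots,z_{m-m_0}$ with $P(z_l)\in\partial U_l$. Since $\Theta^lPa_{-l}=P$ and $\Theta$ is injective, the map $Pa_{-l}$ takes $z_l$ into $\partial U_0$ and $z_{l+1}$ into $\partial U_1$. Hence
\[
K_\Omega(z_l,z_{l+1})\ge K_\Omega(\partial U_0,\partial U_1)>0 .
\]
As $K_\Omega$ is a length metric, $K_\Omega(o,\kappa a_m(o))=K_\Omega(o,a_m(o))$ grows at least linearly in $m$.

Integrating along inner normals gives $K_\Omega(o,z)\le C+C|\log\delta(z)|$. So $\delta(\kappa a_m(o))$ decays exponentially, uniformly in $\kappa$. Now use \eqref{eq:lift}.
\end{proof}

\subsection{Limit fields along geodesic rays}

For $g\in G$, let $\nn_g$ be the normal at a boundary point nearest to $g(o)$. For $\kappa\in K$, put
\[
g_m=\kappa a_m,\qquad\epsilon_m=\|X\|/\Lambda(g_m).
\]

\begin{lemma}\label{lem:direction}
As $m\to\infty$, we have $\epsilon_mg_m^*\nn_{g_m}\to iX$ locally uniformly on $\Omega$, and $\epsilon_{m+1}/\epsilon_m\to e^{-1}$. Both limits are uniform in $\kappa$.
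\end{lemma}

\begin{proof}
Fix a continuous real linear projection $\Pi$ of $C(B,\Cb^d)$ onto $\mf g$, and a Euclidean norm $|\cdot|$ on $\mf g$ for which the $\mf g_j$ are orthogonal. Put $Y(g)=\Pi(g^*(-i\nn_g))$. Proposition~\ref{prop:rescale}, applied along subsequences, shows that as $g\to\infty$,
\begin{gather*}
|Y(g)|\asymp\Lambda(g),\qquad\dist(Y(g),\Wc)=o(|Y(g)|),\\
Y(ga_1)=a_1^*Y(g)+o(|Y(g)|).
\end{gather*}

Suppose $Y\in\Wc$ has no $\mf g_2$-component. Its $\mf g_1$-component is $Y_1=\lim e^{-t/2}a_t^*Y$, which lies in $\Wc$. Then $Y_1+\Rb[Z,Y_1]\subset\Wc$ for every $Z\in\mf g_1$, which forces $Y_1=0$. So $|a_1^*Y|\le|Y|$.

Write $Y(g_m)=Y_m^++Y_m'$, with $Y_m^+\in\mf g_2$ and $Y_m'\perp\mf g_2$. Let $r_m=|Y_m'|/|Y_m^+|\in[0,\infty]$. By the previous paragraph and compactness, there are $R$ and $m_1$ such that
\[
m\ge m_1,\quad r_m\ge R\quad\Longrightarrow\quad|Y(g_{m+1})|\le e^c|Y(g_m)| .
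\]
On the other hand, since $e^{-1/2}<2/3$,
\[
r_m<R\quad\Longrightarrow\quad r_{m+1}\le\tfrac23r_m+o(1).
\]
These statements are uniform in $\kappa$. After increasing $m_1$, the condition $r_m<R$ persists once it holds at some $m\ge m_1$. By Lemma~\ref{lem:growth} it must hold by a time independent of $\kappa$. Hence $r_m\to0$ uniformly.

So every limit field of a sequence $\kappa_ja_{m_j}$ with $m_j\to\infty$ equals $X/\|X\|$. This is the first assertion. The second follows from $a_1^*X=eX$.
\end{proof}

\subsection{The limit set is a sphere}

By Lemma~\ref{lem:direction} and continuous dependence for ordinary differential equations,
\begin{equation}\label{eq:flow}
g_m^{-1}\big(g_m(z)+t\epsilon_m\nn_{g_m}\big)\longrightarrow\exp(itX)z,
\end{equation}
locally uniformly in $(z,t)\in\Omega\times[0,\infty)$ and uniformly in $\kappa$. Define $\Theta_m$ by
\begin{equation}\label{eq:step}
g_m+(e-1)\epsilon_m\nn_{g_m}=g_{m-1}\circ\Theta_m .
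\end{equation}
Then $\Theta_m\to\Theta$. So for all large $m$, independently of $\kappa$, the map $\Theta_m$ sends each of $U$ and $U'$ into itself, and $\|d\Theta_m\|\le e^{-\beta}$ on $U$. Differentiating \eqref{eq:step} and using induction gives
\begin{equation}\label{eq:deriv}
\sup_U\|dg_m\|\le Ce^{-\beta m}.
\end{equation}

\begin{proposition}\label{prop:sphere}
The inclusion $\Bb_k\cong M\to\Omega$ extends to a topological embedding of $\overline{\Bb_k}$ which maps $\partial\Bb_k$ onto $\Lc(\Omega)$. Moreover, $a_1$ is axial.
\end{proposition}

\begin{proof}
By \eqref{eq:step}, \eqref{eq:deriv} and Lemma~\ref{lem:growth}, the differences $g_m(o)-g_{m-1}(o)$ decay exponentially. So $\kappa a_m(o)$ converges to a point $\xi(\kappa)\in\partial\Omega$, uniformly in $\kappa$, and $\xi$ is continuous. By \eqref{eq:deriv} and Vitali's theorem, $\kappa a_m\to\xi(\kappa)$ uniformly on compact subsets of $\Omega$, again uniformly in $\kappa$.

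Thus the inclusion extends continuously to $\overline{\Bb_k}$, sending the endpoint of the ray $t\mapsto\kappa a_t(o)$ to $\xi(\kappa)$. Since $G=K\{a_t:t\ge0\}K$, we have $\Lc(\Omega)=\xi(K)$.

Now fix $\kappa$, and put $p=\xi(\kappa)$ and $\nn=\nn(p)$. Since $\nn_{g_m}\to\nn$, estimate \eqref{eq:harnack} allows us to replace $\nn_{g_m}$ by $\nn$ in \eqref{eq:flow} and \eqref{eq:step}. With the new maps $\Theta_m$ we get, for $l>m$ and $m$ large,
\[
g_l(o)+(e-1)(\epsilon_{m+1}+\dots+\epsilon_l)\nn=g_m\Theta_{m+1}\cdots\Theta_l(o)\in g_m(U').
\]
Letting $l\to\infty$ gives
\begin{equation}\label{eq:shadow}
p+s_m\nn\in g_m(U'),\qquad s_m=(e-1)\sum_{l>m}\epsilon_l=e^{-m+o(m)} .
\end{equation}
Since $s_{m-1}-s_m=(e-1)\epsilon_m$, it follows from \eqref{eq:flow} that there is a compact $L\subset\Omega$ with
\begin{equation}\label{eq:normal}
p+[s_m,s_{m-1}]\nn\subset\kappa a_m(L)\qquad\text{for all large }m.
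\end{equation}

Suppose $\xi(\kappa)=\xi(\kappa')$. We may use the same $L$ for both. By \eqref{eq:normal}, $\kappa a_m(L)$ meets $\kappa'a_{m'}(L)$ for arbitrarily large $m$ and $m'$. By properness, the points $\kappa a_m(o)$ and $\kappa'a_{m'}(o)$ are then at bounded distance in the ball $M$. So the two rays have the same endpoint. The extension is therefore injective, and hence an embedding.

Finally, choose $\kappa_0\in K$ with $\kappa_0a_m=a_{-m}\kappa_0$. Applying \eqref{eq:normal} to the identity and to $\kappa_0$ shows that $a_1$ is axial.
\end{proof}

\subsection{The type of a limit point}

\begin{proposition}\label{prop:type}
Every $p\in\Lc(\Omega)$ has type at most $1/\min_l\alpha_l$.
\end{proposition}

\begin{proof}
Write $p=\xi(\kappa)$. Let $f:(\Cb,0)\to(\Cb^d,p)$ have multiplicity $n$, and suppose $\dist(f,\partial\Omega)=O(|f-p|^\tau)$. There is $c_1>0$ such that, for large $m$,
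\[
f(\zeta)+s_m\nn(p)\in\Omega\qquad\text{when}\qquad|\zeta|<\rho_m:=c_1s_m^{1/(n\tau)} .
\]
The map $g_m^{-1}(f+s_m\nn(p))$ sends this disc into the bounded domain $\Omega$. By \eqref{eq:shadow} it sends the center into $U'$. So by the Cauchy estimates it sends $\{|\zeta|\le\eta\rho_m\}$ into $U$, for some $\eta>0$ independent of $m$. Now \eqref{eq:deriv} gives
\[
s_m^{1/\tau}\le C_1|f(\eta\rho_m)-p|\le C_2e^{-\beta m}.
\]
Since $s_m=e^{-m+o(m)}$, we get $\tau\le1/\beta$. The number $\beta<\min_l\alpha_l$ was arbitrary.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:convex}}\label{sec:proofs}

We will use the following observation twice. Let $\SLt\to G$ be a non-trivial homomorphism. If $s_j\cdot0\to\partial\Db$, then the adjoint action of $s_j$ is unbounded, so the images of the $s_j$ tend to infinity in $G$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\Lc(\Omega)$ contains no disc, every limit map is constant. So (A) holds. If $\sigma,\sigma':\Db\to\Omega$ are equivariant and holomorphic, and $s_j\cdot0\to\partial\Db$, then
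\[
\sigma(s_j\cdot0)-\sigma'(s_j\cdot0)=s_j\sigma(0)-s_j\sigma'(0)\to0 .
\]
So $\sigma=\sigma'$ by the maximum principle, and (B) holds.

By Propositions~\ref{prop:nonelem} and~\ref{prop:axial}, each of (a) and (b) gives a rotation. Given a rotation, Proposition~\ref{prop:ball} yields (c) and (1), and Proposition~\ref{prop:sphere} yields (b) and (2). Propositions~\ref{prop:balanced} and~\ref{prop:type}, applied to the rotation $E$ of Section~\ref{sec:limit}, yield (3) and (4). Finally (c) implies (a), because $\Aut(\Bb_k)$ is simple and not amenable.
\end{proof}

For Theorem~\ref{thm:convex} we recall some results of \cite{Z2}. Let $\Omega$ be as in that theorem. A \emph{face} is the intersection of $\partial\Omega$ with a complex affine tangent hyperplane. An automorphism is \emph{hyperbolic} if its forward and backward orbits approach two different faces.
\begin{enumerate}
\item[(Z1)] A subgroup whose orbits accumulate on two different faces contains a hyperbolic element. The hyperbolic elements form an open subset of $G$. (Propositions 3.10 and 4.1.)
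\item[(Z2)] If $h$ is hyperbolic, then $h^m$ converges to a constant map as $m\to+\infty$. (Combine Theorem 3.5 with Propositions 2.4 and 4.5.)
\item[(Z3)] High powers of a hyperbolic element map the complement of any neighborhood of its repelling face into any neighborhood of its attracting face. If $b_j$ are not hyperbolic and $b_j(o)\to x\in\partial\Omega$, then $b_j(\Omega\setminus V)\subset V$ for each neighborhood $V$ of the face of $x$ and all large $j$. (Propositions 4.2 and 3.8.)
\item[(Z4)] The normal closure of a hyperbolic element contains a hyperbolic element whose two faces avoid any given finite set of faces. (Theorem 6.1.)
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
It suffices to verify (A), (B) and (a). Proposition~\ref{prop:nonelem} then gives a rotation, and the conclusions follow as above.

For (A), a real supporting hyperplane that meets the image of a limit map contains the whole image, by the maximum principle. It is then the tangent hyperplane at every point of the image.

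For (B), let $\sigma,\sigma'$ be equivariant holomorphic discs. The boundary cluster values of $\sigma$ are accumulation points of an orbit of $\SLt$. They do not all lie in one face, since otherwise $\sigma(\Db)$ would lie in a tangent hyperplane. By (Z1), a non-empty open set of elements of $\SLt$ act hyperbolically on $\Omega$. None of them fixes a point of $\Db$. So a non-empty open subset of them act hyperbolically on $\Db$, and their attracting points cover an arc of $\partial\Db$.

For such an element $s$, the sequence $s^m\cdot0$ converges non-tangentially, and $(\sigma-\sigma')(s^m\cdot0)\to0$ by (Z2). Thus the bounded holomorphic map $\sigma-\sigma'$ has boundary value zero almost everywhere on an arc. So $\sigma=\sigma'$.

For (a) we follow an argument from \cite[Section 7]{Z2}. Let $A$ be a non-compact closed normal subgroup, and take $b_j\in A$ with $b_j(o)\to x\in\partial\Omega$. Suppose no $b_j$ is hyperbolic. By (Z1) and (Z4), choose a hyperbolic $h\in G$ whose faces differ from the face of $x$. By (Z3), for large $m$ the points $h^mb_jh^{-m}(o)$ accumulate near the attracting face of $h$. So the orbits of $A$ accumulate on two different faces.

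In either case, then, $A$ contains a hyperbolic element. By (Z4) it contains two hyperbolic elements with four distinct faces. By (Z3) and the ping-pong lemma, suitable powers of them generate a discrete free group of rank two. So $A$ is not amenable, and $G$ is non-elementary.
\end{proof}

\end{document}
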